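# Parametric bootstrap inference for stratified models with exponentially many nuisance parameters

Claude

*Autonomous unpublished manuscript*

## Abstract

Likelihood inference about a scalar parameter in a stratified model is distorted by stratum-specific nuisance parameters when the number $q$ of strata is large relative to the stratum sample size $m$. Parametric bootstrap is known to remove the distortion when $q=o(m^3)$, and double bootstrap when $q=o(m^5)$. We prove that one level of constrained bootstrap suffices for exponentially many strata, if samples are simulated at nuisance values chosen to reproduce an estimate of the bias of the profile score. In analytic models, discrete or continuous, the resulting signed likelihood root, score and Wald tests have size error $O(m^{-1})$ and full local power for $m\le q\le \exp(c_0m)$, where $c_0>0$. The exponential range is optimal: efficient tests exist throughout the class of models if and only if $\log q=o(m)$. Furthermore, for each model and each growth rate $q\ge m$, the bootstrap tests based on the signed likelihood root and on the score are efficient whenever some test is.

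## 1 Introduction

Tests about a scalar parameter are commonly obtained by referring the signed likelihood root, the score statistic or the Wald statistic to the standard normal distribution. With $q$ strata of size $m$ and one nuisance parameter per stratum, the profile score has bias of order $q$ and standard deviation of order $(mq)^{1/2}$. The normal approximation therefore requires $q=o(m)$. Analytical modifications extend this to $q=o(m^3)$ (Sartori, 2003).

Parametric bootstrap achieves the same extension automatically. Bellio et al. (2020) show that, for $q=O(m^\alpha)$ with $1\le\alpha<3$, bootstrap $p$-values are uniform with error $O(m^{(\alpha-3)/2})$. Their argument assumes an Edgeworth expansion and does not cover discrete data. Higgins and Jochmans (2024) establish bootstrap validity in fixed-effect panel models, and Heller and Jochmans (2026) extend the range to $q=o(m^5)$ by a double bootstrap.

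Other methods change the estimating function. Building on the projected scores of Waterman and Lindsay (1996), Bonhomme et al. (2024) obtain valid inference for $q=o(m^k)$ from orthogonalization to any fixed order $k$. Dhaene and Weidner (2023) iterate a bias correction of the score. Beyhum et al. (2026) obtain exponentially small bias for average effects in models with finitely many outcomes, and also discuss the common parameter. We are not aware of a result that determines how many strata are compatible with efficient testing, or of a bootstrap of the standard pivots that is valid beyond a polynomial range.

We give both. The pivots are left unchanged, and only the nuisance values used for simulation are altered. The resulting *matched bootstrap* has error $O(m^{-1})$ for $m\le q\le\exp(c_0m)$. This equals the order found by Bellio et al. (2020) at $\alpha=1$ and improves on it for every $\alpha>1$. No Edgeworth expansion is assumed, but the log-likelihood must be analytic and the nuisance parameters bounded. We then give a necessary and sufficient condition for an efficient test to exist, and show that matched bootstrap is efficient under exactly that condition. Examples show that ordinary constrained bootstrap does fail at $q\asymp m^3$, and that the exponential range cannot be enlarged in order.

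Several of the tools have known origins. Choosing parameters so that simulated statistics match observed ones is the principle of indirect inference (Gouriéroux et al., 1993). Unbiased estimation of polynomial approximations, with lower bounds from moment-matching priors, comes from functional estimation (Lepski et al., 1999; Cai and Low, 2011). The duality step in our converse adapts an argument of Polyanskiy and Wu (2019).

## 2 Background

Let $Y_{ij}$ $(i=1,\dots,q;\ j=1,\dots,m)$ be independent, with densities $g_{ij}(y;\psi,\lambda_i)$ relative to $\sigma$-finite measures. The densities may depend on fixed covariates. Put $n=mq$, $\lambda=(\lambda_1,\dots,\lambda_q)$, $\theta=(\psi,\lambda)$, $l_{ij}=\log g_{ij}$ and $l_i=\sum_j l_{ij}$. Subscripts on $U$ and $i$ denote components of the score and of the expected information. The efficient score is
$$
U_{\psi|\lambda}=\sum_i U_{\psi|\lambda_i},\qquad U_{\psi|\lambda_i}=U^i_\psi-i_{\psi\lambda_i}i_{\lambda_i\lambda_i}^{-1}U_{\lambda_i},
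$$
and its variance is $i_{\psi\psi|\lambda}=\sum_i i_{\psi\psi|\lambda_i}$.

With $\hat\lambda_{i\psi}$ the constrained maximum likelihood estimate, define
$$
l_p^i(\psi)=l_i(\psi,\hat\lambda_{i\psi}),\qquad U_p^i=U_\psi^i(\psi,\hat\lambda_{i\psi}),\qquad j_p^i=-(l_p^i)'',\qquad I_i=i_{\psi\psi|\lambda_i}(\psi,\hat\lambda_{i\psi}).
$$
Their sums over strata are $l_p$, $U_p$, $j_p$ and $I$. The three pivots are
$$
R=\operatorname{sign}(\hat\psi-\psi)\,[2\{l_p(\hat\psi)-l_p(\psi)\}]^{1/2},\qquad S=U_p/I^{1/2},\qquad T=(\hat\psi-\psi)\,j_p(\hat\psi)^{1/2},
$$
with $T=0$ when its formula is undefined.

The tested value $\psi$ is fixed throughout, and $\mathrm{pr}_\lambda$ and $E_\lambda$ refer to $(\psi,\lambda)$. Given a data-dependent vector $\lambda^\dagger$, a dagger marks quantities belonging to a sample simulated at $(\psi,\lambda^\dagger)$. The bootstrap $p$-value for $Q\in\{R,S,T\}$ is
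$$
p^Q=\mathrm{pr}^\dagger(Q^\dagger\le Q).
$$
Ordinary constrained bootstrap takes $\lambda^\dagger=\hat\lambda_\psi$. For that choice and $u\in(0,1)$, the result of Bellio et al. (2020) is
$$
\mathrm{pr}_\lambda(p^Q\le u)=u+O(m^{(\alpha-3)/2})\qquad(\alpha<3).\tag{1}
$$

We suppose that each $\lambda_i$ lies in a compact interval $\Lambda$. For some $\rho>0$, let $\Lambda^+$ be the set of real points within $\rho$ of $\Lambda$, and let $\Psi$ be a compact interval containing $[\psi-\rho,\psi+\rho]$. The parameter space of a stratum is $\Theta=\Psi\times\Lambda^+$. Likelihoods are maximized over this space, with any measurable choice among maximizers. Let $\Omega$ be the set of points of $\mathbb C^2$ at distance less than $2\rho$ from $\Theta$. Two conditions are assumed throughout.

**(C1)** Each $l_{ij}(\cdot\,;y)$ extends holomorphically to $\Omega$ and is bounded there in modulus by $M_{ij}(y)\ge1$. For a constant $K$, $E_\vartheta\exp(M_{ij}/K)\le2$ for all $\vartheta\in\Theta$.

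**(C2)** For a constant $\kappa>0$ and all $\vartheta,\vartheta'\in\Theta$,
$$
\sum_{j}E_\vartheta\{l_{ij}(\vartheta)-l_{ij}(\vartheta')\}\ge\kappa m|\vartheta-\vartheta'|^2 .
$$
When $\vartheta$ and $\vartheta'$ have the same first coordinate, each summand is at least $\kappa|\vartheta-\vartheta'|^2$.

We assume $q\ge m$, and limits are taken as $m\to\infty$. The model may change with $m$, provided that $\rho,K,\kappa,\Psi,\Lambda$ do not. Positive constants $c$ and $C$ may change from line to line. They depend only on these quantities and on the level $u$. In proofs we may take $m$ to be large.

Let $z_u=\Phi^{-1}(u)$. A local alternative to $\theta=(\psi,\lambda)$ is a sequence
$$
\theta'=(\psi-\delta\, i_{\psi\psi|\lambda}^{-1/2},\ \lambda'),\qquad 0\le\delta=O(1),\qquad \max_i|\lambda_i'-\lambda_i|=O(n^{-1/2}).
$$
A sequence of tests $\varphi$ is called *efficient* if, for every sequence $\lambda\in\Lambda^q$ and every local alternative,
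$$
E_\theta\varphi\le u+o(1),\qquad E_{\theta'}\varphi\ge\Phi(z_u+\delta)-o(1).\tag{2}
$$
The right-hand side is the local power of the test based on $U_{\psi|\lambda}$, evaluated at the true nuisance parameter.

## 3 Two-index asymptotic theory for matched bootstrap

Write $b(\lambda)=\sum_ib_i(\lambda_i)=E_\lambda U_p$ and $\sigma^2(\lambda)=\mathrm{Var}_\lambda U_p$, and let
$$
W=\{U_p-b(\lambda)\}/\sigma(\lambda).
$$
An *additive estimator* of $b(\lambda)$ has the form $D=\sum_iD_i(Y_i)$, where $Y_i$ is the data in stratum $i$. Its maximal risk and the additive minimax risk are
$$
\mathcal R(D)=\sup_{\lambda\in\Lambda^q}E_\lambda\{D-b(\lambda)\}^2,\qquad \mathcal R=\inf_D\mathcal R(D).
$$
Minimizing $\mathcal R(D)$ is a convex problem that involves the model but not the data. Unless otherwise stated, $D$ is any additive estimator with $\mathcal R(D)\le\mathcal R+q/m$.

We also need a summary of the curvature of the profile log-likelihood. For $|t|\le m^{-1/2}$, let
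$$
G_i(t)=\frac{l_p^i(\psi+t)-l_p^i(\psi)}{t}-U_p^i\quad(t\ne0),\qquad J_i(t)=j_p^i(\psi+t).
$$
We replace $J_i$ by the zero function unless it exists, is continuously differentiable, and is bounded by $m^2$ together with its derivative. Put $A_i=(I_i,G_i,J_i)$ and $A=\sum_iA_i=(I,G,J)$, with the norm
$$
\|A\|=|I|+\sup_t\frac{|G(t)|}{|t|+m^{-1}}+\sup_t|J(t)|.
$$
Matched bootstrap simulates at $(\psi,\lambda^\dagger)$, where $\lambda^\dagger\in\Lambda^q$ is any measurable choice that comes within $m^{-1}$ of minimizing
$$
\Delta(\lambda')=n^{-1/2}\left\{|D-b(\lambda')|+m^{-1}\|A-E_{\lambda'}A\|\right\}\tag{3}
$$
over $\lambda'\in\Lambda^q$. Such a choice exists because $\Delta$ is continuous. The same $\lambda^\dagger$ serves for all three pivots, and the test rejects when $p^Q\le u$.

The main results are as follows.

**Theorem 1.** *For any additive estimator $D$, any $\lambda\in\Lambda^q$ and $Q\in\{R,S\}$, matched bootstrap satisfies*
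$$
|\mathrm{pr}_\lambda(p^Q\le u)-u|\le C\left[m^{-1}+\{\mathcal R(D)/n\}^{1/2}\right].\tag{4}
$$
*The same bound holds for the probability that exactly one of the events $\{p^Q\le u\}$ and $\{W\le z_u\}$ occurs. Both statements hold for $Q=T$ with $Cqe^{-cm}$ added to the bound.*

**Theorem 2.** *There is an explicit additive estimator such that, for all $i$ and all $\lambda_i\in\Lambda$,*
$$
|E_{\lambda_i}D_i-b_i(\lambda_i)|\le Ce^{-cm},\qquad E_{\lambda_i}\{D_i-b_i(\lambda_i)\}^2\le C/m.\tag{5}
$$
*Consequently there is a constant $c_0>0$ such that, for $m\le q\le\exp(c_0m)$ and $Q\in\{R,S,T\}$,*
$$
\sup_{\lambda\in\Lambda^q}|\mathrm{pr}_\lambda(p^Q\le u)-u|\le C/m,\tag{6}
$$
*and the three tests are efficient. This holds both for the explicit estimator and for any $D$ with $\mathcal R(D)\le\mathcal R+q/m$.*

**Theorem 3.** *For any growth rate $q\ge m$, the following are equivalent:*

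1. *$\mathcal R/n\to0$;*
2. *the matched bootstrap tests based on $R$ and on $S$ are efficient;*
3. *some sequence of tests is efficient.*

**Theorem 4.** *If $\limsup m^{-1}\log q>0$, there is a sequence of models satisfying (C1) and (C2), with fixed constants, in which no sequence of tests is efficient. If $\limsup m^{-1}\log q=\infty$, this happens in a single model that does not depend on $i$, $j$ or $m$. In both cases, along a subsequence, every test has worst-case power at distance $2n^{-1/2}$ from $\psi$ no larger than its size plus $o(1)$.*

By Theorems 2 and 4, efficient tests exist in all sequences of models satisfying (C1) and (C2) if and only if $\log q=o(m)$.

The intuition is that ordinary constrained bootstrap implicitly estimates $b(\lambda)$ by $b(\hat\lambda_\psi)$. This has bias of order $q/m$, and division by $n^{1/2}$ gives the error in (1). Matching passes the accuracy of a better estimator on to the bootstrap distribution. The individual $\lambda_i^\dagger$ need not be close to the $\lambda_i$.

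The proofs use three lemmas, which hold uniformly in $\lambda\in\Lambda^q$. The lemmas and (5) are proved in the Appendix, and Theorem 4 is proved in Section 4.3.

**Lemma 1.** *(a) We have $U_p^i=U_{\psi|\lambda_i}+N_i$ with $E_\lambda N_i^4\le C$, so that $|b_i|\le C$. Both $\mathrm{Var}_\lambda U_p^i$ and $E_\lambda I_i$ equal $i_{\psi\psi|\lambda_i}+O(1)$. Both $I_i$ and $i_{\psi\psi|\lambda_i}$ lie in $[cm,Cm]$.*

*(b) For every set $\mathcal S$ of strata, $E_\lambda\|\sum_{i\in\mathcal S}(A_i-E_\lambda A_i)\|^2\le Cn$.*

**Lemma 2.** *(a) We have $\sup_x|\mathrm{pr}_\lambda(W\le x)-\Phi(x)|\le C/m$.*

*(b) Let $V_i=V_i(Y_i)$ take values in a normed space, with $E_\lambda\|\sum_{i\in\mathcal S}V_i\|\le v$ for every $\mathcal S$. Then, for real $x$ and $y\ge0$,*
$$
\mathrm{pr}_\lambda\Big(|U_p-x|\le y+\Big\|\sum_iV_i\Big\|\Big)\le C\{m^{-1}+(y+v)n^{-1/2}\}.
$$

**Lemma 3.** *For each pivot $Q$ there is a set $\mathcal Y_Q$ of samples, not depending on $\lambda$, with the following properties. Its complement has probability at most $C/m$, or at most $C(m^{-1}+qe^{-cm})$ if $Q=T$. For two samples in $\mathcal Y_Q$, the difference $Q^\dagger-Q$ is nonzero and has the sign of $U_p^\dagger-U_p$ whenever*
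$$
|U_p^\dagger-U_p|>C\,(|a|+|a^\dagger|+m^{-1})\,\|A^\dagger-A\|,\qquad a=U_p/n,\quad a^\dagger=U_p^\dagger/n .
$$

### Proof of Theorem 1

Let $\varepsilon=m^{-1}+\{\mathcal R(D)/n\}^{1/2}$ and $\Xi=\Delta(\lambda)+m^{-1}$. For $Q=T$, add $qe^{-cm}$ to both. Lemma 1(b) gives $E_\lambda\Xi^2\le C\varepsilon^2$.

The true $\lambda$ is a candidate in the minimization of (3), so $\Delta(\lambda^\dagger)\le\Xi$. Hence
$$
|b(\lambda^\dagger)-b(\lambda)|\le2n^{1/2}\Xi,\qquad \|E^\dagger A^\dagger-A\|\le mn^{1/2}\Xi,\qquad|\sigma^2(\lambda^\dagger)-\sigma^2(\lambda)|\le Cn\Xi.\tag{7}
$$
The last bound uses $m\le n^{1/2}$, the identity $\sigma^2(\lambda')=E_{\lambda'}I+O(q)$, and the fact that $I$ is a component of $A$.

Since $\lambda^\dagger\in\Lambda^q$, the lemmas apply to the bootstrap distribution conditionally on the data. Lemma 2(a) and (7) give
$$
|\mathrm{pr}^\dagger(U_p^\dagger\le U_p)-\Phi(W)|\le C(1+|W|)\Xi .
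$$

Suppose that the observed sample is in $\mathcal Y_Q$. We have
$$
|a^\dagger|\le|a|+|U_p^\dagger-U_p|/n,\qquad |a|+m^{-1}\le C(1+|W|)/m .
$$
By Lemma 3, the events $\{Q^\dagger\le Q\}$ and $\{U_p^\dagger\le U_p\}$ therefore coincide unless one of the following occurs:
$$
Y^\dagger\notin\mathcal Y_Q,\qquad\|A^\dagger-A\|\ge cn,\qquad|U_p^\dagger-U_p|\le Cm^{-1}(1+|W|)\|A^\dagger-A\|.
$$
The first has bootstrap probability at most $C\Xi$. So does the second, by Markov's inequality, Lemma 1(b) and (7).

For the third, use $\|A^\dagger-A\|\le mn^{1/2}\Xi+\|A^\dagger-E^\dagger A^\dagger\|$. Lemma 2(b) then applies with $y=C(1+|W|)n^{1/2}\Xi$ and $v=C(1+|W|)n^{1/2}/m$, and bounds the probability by $C(1+|W|)\Xi$. Thus, on $\mathcal Y_Q$,
$$
|p^Q-\Phi(W)|\le C(1+|W|)\Xi.\tag{8}
$$

Now suppose that (8) holds and exactly one of $\{p^Q\le u\}$ and $\{W\le z_u\}$ occurs. Then $|\Phi(W)-u|\le C(1+|W|)\Xi$, and there are two cases.

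If $|W-z_u|>1$, then $(1+|W|)\Xi\ge c$. This has probability at most $C\varepsilon$, by the Markov and Cauchy–Schwarz inequalities.

If $|W-z_u|\le1$, then $|W-z_u|\le C\Xi$, and so
$$
|U_p-b(\lambda)-\sigma(\lambda)z_u|\le Cn^{1/2}\varepsilon+C\{|D-E_\lambda D|+m^{-1}\|A-E_\lambda A\|\}.
$$
Lemma 2(b), with $y$ and $v$ at most $Cn^{1/2}\varepsilon$, bounds the probability of this event by $C\varepsilon$.

The complement of $\mathcal Y_Q$ also has probability at most $C\varepsilon$. This proves the second assertion of the theorem, and Lemma 2(a) then gives (4). ∎

### Local power and proof of Theorem 2

Let $L$ be the likelihood ratio of a local alternative $\theta'$ to $\theta$, and let $V=(\theta'-\theta)^\top U(\theta)$. By (C1), the cubic remainder in the Taylor expansion of $\log L$ is $O_p(n^{-1/2})$, and the quadratic term has variance $O(n^{-1})$. Hence
$$
\log L=V-\tfrac12\mathrm{Var}(V)+o_p(1).
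$$
Lemma 1(a) gives $W=U_{\psi|\lambda}/i_{\psi\psi|\lambda}^{1/2}+o_p(1)$, and the covariance of the leading term with $V$ is $-\delta$.

By Lyapunov's theorem and Le Cam's lemmas (van der Vaart, 1998, Chapter 6), $\theta'$ is contiguous to $\theta$, and $W+\delta$ is asymptotically standard normal under $\theta'$. So the infeasible test $\varphi_0=1(W\le z_u)$ satisfies (2) with asymptotic equality. By contiguity, so does a matched bootstrap test whenever the bound in Theorem 1 tends to zero. This proves that statement 1 implies statement 2 in Theorem 3.

An estimator satisfying (5) has $\mathcal R(D)\le C(q/m+q^2e^{-2cm})$. For $q\le\exp(c_0m)$ with $c_0$ small, it follows that $\mathcal R(D)/n\le Cm^{-2}$ and $qe^{-cm}\le C/m$. Theorem 1 then yields (6) and efficiency. ∎

### Proof of Theorem 3

It remains to show that statement 3 implies statement 1. Let $\varphi$ be efficient.

*Step 1: $\varphi$ is equivalent to $\varphi_0$.* This is the usual uniqueness argument for efficient tests (Choi et al., 1996). Take $\delta=1$ and
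$$
\lambda_i'=\lambda_i+i_{\psi\psi|\lambda}^{-1/2}\,i_{\psi\lambda_i}/i_{\lambda_i\lambda_i},
$$
so that $\log L=-W-1/2+o_p(1)$. With $k=\exp(-z_u-1/2)$, condition (2) gives
$$
E_\lambda\{(\varphi_0-\varphi)(L-k)\}\le o(1).
$$
The negative part of the integrand tends to zero in probability. It is also uniformly integrable, by contiguity. Hence the whole integrand tends to zero in probability. Since $L$ has a continuous limit distribution and the sequence $\lambda$ was arbitrary,
$$
\sup_{\lambda\in\Lambda^q}E_\lambda|\varphi-1(W\le z_u)|\to0.\tag{9}
$$

*Step 2: a large risk produces two close priors.* Suppose that $\mathcal R\ge cn$ along a subsequence, and restrict attention to it. Let $\pi_i$ be probability measures on $\Lambda$, and let $\nu_i$ be signed measures of total variation at most one. For bounded $D_i$, define
$$
\mathcal L(D;\pi,\nu)=\mathcal R^{1/2}\sum_i\int(b_i-E_{\lambda_i}D_i)\,d\nu_i+\sum_i\int E_{\lambda_i}D_i^2\,d\pi_i .
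$$
Its maximum over $(\pi,\nu)$ is $\mathcal R^{1/2}x+y$, where
$$
x=\sum_i\sup_{\lambda_i}|b_i-E_{\lambda_i}D_i|,\qquad y=\sum_i\sup_{\lambda_i}E_{\lambda_i}D_i^2 .
$$
Since $x^2+y\ge\mathcal R(D)\ge\mathcal R$, this maximum is at least $\mathcal R$.

The function $\mathcal L$ is convex in $D$. It is affine and continuous in $(\pi,\nu)$, which ranges over a weak-star compact convex set. Under these conditions the infimum and the maximum can be interchanged (Fan, 1953). So there is a single pair $(\pi,\nu)$ with $\mathcal L(D;\pi,\nu)\ge\mathcal R$ for all bounded $D$.

Taking $D=0$ gives
$$
B:=\mathcal R^{1/2}\sum_i\int b_i\,d\nu_i\ge\mathcal R .
$$
Let $g_\nu$ denote the density of a stratum integrated against a measure $\nu$, and put $\chi_i=\int g_{\nu_i}^2/g_{\pi_i}$. Taking for $D_i$ truncations of $\mathcal R^{1/2}g_{\nu_i}/(2g_{\pi_i})$ gives $\mathcal R\sum_i\chi_i/4\le B$. After multiplying every $\nu_i$ by $(\mathcal R/B)^{1/2}\le1$, we have
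$$
\sum_i\chi_i\le4,\qquad\sum_i\int b_i\,d\nu_i=B^{1/2}\ge\mathcal R^{1/2}.
$$

Next replace $\nu_i$ by $\nu_i-\nu_i(\Lambda)\pi_i$. This does not increase $\chi_i$. Because $\nu_i(\Lambda)^2\le\chi_i$, it changes the second sum by at most $Cq^{1/2}=o(\mathcal R^{1/2})$. The positive and negative parts $\nu_i^+$ and $\nu_i^-$ now have a common mass $v_i\le1$. Define the probability measures
$$
\pi_{0i}=(1-v_i/2)\pi_i+\nu_i^-/2,\qquad\pi_{1i}=(1-v_i/2)\pi_i+\nu_i^+/2 .
$$

For $k=0,1$, let $P_k$ be the distribution of the data when the $\lambda_i$ are drawn independently from $\pi_{ki}$. Let $\bar b_k$ be the corresponding mean of $b(\lambda)$. Then
$$
\bar b_1-\bar b_0\ge\mathcal R^{1/2}/4\ge cn^{1/2}.\tag{10}
$$
Since $g_{\pi_{1i}}\ge g_{\pi_i}/2$, we also have
$$
E_{P_1}(dP_0/dP_1)^2\le\prod_i(1+\chi_i/2)\le e^2,
$$
so $P_0$ is contiguous to $P_1$.

*Step 3: a contradiction.* Let $s_k^2=E_{P_k}I$ and $W_k=(U_p-\bar b_k)/s_k$. Under the $k$th prior, Lemma 1 and independence give
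$$
b(\lambda)=\bar b_k+O_p(q^{1/2}),\qquad I=s_k^2+o_p(n),\qquad\sigma^2(\lambda)=I+o_p(n).
$$
Hence $W_k=W+o_p(1)$ is asymptotically standard normal under $P_k$. By (9), $\varphi-1(W_k\le z_u)\to0$ in $P_k$-probability.

By contiguity, the approximations to $I$ and $\varphi$ for $k=1$ also hold under $P_0$. Therefore $s_1/s_0\to1$, and
$$
P_0\{1(W_0\le z_u)\ne1(W_1\le z_u)\}\to0 .
$$
By (10), however, the two indicators differ whenever $z_u<W_0<z_u+c$. That event has positive limiting probability, which is a contradiction. ∎

## 4 Examples

### 4.1 Exponential family models

Bellio et al. (2020) study beta, curved normal, gamma and Behrens–Fisher models. In each, one observation follows a two-dimensional regular exponential family. Its natural parameter is an analytic one-to-one function of $(\psi,\lambda_i)$ with nonsingular Jacobian.

For compact $\Psi$ and $\Lambda$ and small $\rho$, (C1) holds with $M_{ij}$ a multiple of one plus the norm of the sufficient statistic. Condition (C2) holds because, on compact sets, the Kullback–Leibler divergence is bounded below by a multiple of the squared distance between natural parameters.

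Their truncated and logistic regressions have natural parameter $\lambda_i+x_{ij}\psi$. Both conditions hold if the covariates are bounded and their within-stratum variances are bounded away from zero. Thus (6) applies to all six models, including the discrete one.

### 4.2 A normal model where ordinary bootstrap fails

Let $Y_{ij}$ be normal with mean $\lambda_i$ and variance $\exp(\psi e^{\lambda_i})$. This model satisfies (C1) and (C2) by the argument above. Take $\psi=0$ and all $\lambda_i=0$, and suppose that $q/m^3\to\gamma\in(0,\infty)$.

With probability tending to one, $\hat\lambda_{i\psi}$ is the stratum mean $\bar Y_i$ for every $i$, and
$$
S=\frac{\sum_ie^{\bar Y_i}(X_i-m)}{(2m\sum_ie^{2\bar Y_i})^{1/2}},
$$
where the $X_i$ are $\chi^2_{m-1}$ variables independent of the means. If the $\bar Y_i$ are independent $N(0,v)$ with $v=O(m^{-1})$, then, given the means, $S$ is asymptotically normal with unit variance and mean
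$$
-(q/2m)^{1/2}e^{-v/2}+o_p(1).
$$

For the data, $v=1/m$. For an ordinary constrained bootstrap sample, the means have unconditional variance $v=2/m$. The two centres differ by $(\gamma/8)^{1/2}+o_p(1)$, and therefore
$$
\mathrm{pr}_\lambda(p^S\le u)\to\Phi\{z_u+(\gamma/8)^{1/2}\}>u .
$$
The restriction $\alpha<3$ in (1) thus cannot be removed without changing the procedure.

### 4.3 A paired binary model

This example proves Theorem 4. Let each $Y_{ij}$ be a pair of independent Bernoulli variables with success probabilities
$$
\lambda_i\qquad\text{and}\qquad \tfrac12+\psi+f(\lambda_i).
$$
Take $\Lambda=[1/4,3/4]$, $\Psi=[-1/8,1/8]$ and $\rho\le1/100$, and test $\psi=0$. Suppose that $f$ is real on the real line, and is holomorphic and bounded by $1/8$ within distance $3\rho$ of $\Lambda$. Then (C1) holds. So does (C2), by Pinsker's inequality and the Lipschitz continuity of $f$. The constants depend only on $\rho$.

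Let $\mathcal T_d(x)=\cos\{d\arccos(4x-2)\}$ be the Chebyshev polynomial of degree $d$ on $\Lambda$. Within $3\rho$ of $\Lambda$ it is bounded by $e^{\gamma d}$, where $\gamma=\gamma(\rho)\to0$ as $\rho\to0$. It alternates between $1$ and $-1$ at $d+1$ points of $\Lambda$.

The divided difference at those points has weights of alternating sign and annihilates polynomials of degree less than $d$. Its normalized positive and negative parts give probability measures $\pi_+$ on $\{\mathcal T_d=1\}$ and $\pi_-$ on $\{\mathcal T_d=-1\}$. These have the same moments of every order less than $d$.

Take $f=f_0+n^{-1/2}\mathcal T_d$, where $f_0$ is a polynomial of degree $d_0$ and $d>m(1+d_0)$. Compare $\psi=0$, with the $\lambda_i$ drawn from $\pi_-$, and $\psi=-2n^{-1/2}$, with the $\lambda_i$ drawn from $\pi_+$. In both cases the second success probability is
$$
\tfrac12+f_0(\lambda_i)-n^{-1/2}.
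$$
Each stratum outcome therefore has probability given by the same polynomial in $\lambda_i$, of degree less than $d$. The two marginal distributions of the data are identical, so every test satisfies
$$
\inf_\lambda E_{(-2n^{-1/2},\lambda)}\varphi\le\sup_\lambda E_{(0,\lambda)}\varphi.\tag{11}
$$
This contradicts (2), because $i_{\psi\psi|\lambda}\asymp n$.

Suppose first that $\log q\ge c_1m$ along a subsequence, for some $c_1>0$. Choose $\rho$ with $\gamma\le c_1/4$, and take $f_0=0$ and $d=m+1$. Then $n^{-1/2}e^{\gamma d}\le1/8$ for large $m$ in the subsequence, so $f$ is admissible and (11) holds. For other $m$, take $f=0$.

Suppose next that $m^{-1}\log q$ is unbounded. Starting from $d_0=0$ and $n_0=1$, choose $m_1<m_2<\cdots$ recursively, with total sample sizes $n_k$ and degrees $d_k=m_k(1+d_{k-1})+1$, so that
$$
n_k^{-1/2}e^{\gamma d_k}\le2^{-k-3},\qquad n_{k-1}n_k^{-1/2}\le2^{-k}.
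$$
The fixed function $f=\sum_kn_k^{-1/2}\mathcal T_{d_k}$ is then admissible. At $m=m_k$, inequality (11) holds for its $k$th partial sum. The remaining terms change the distribution of the data by at most $n_k\sum_{l>k}n_l^{-1/2}\le2^{-k}$ in total variation. Hence (11) holds up to $o(1)$. ∎

The same argument applies to $f(x)=n^{-1/2}\cos\{2\pi(m+1)(x-1/4)\}$, which alternates at $m+2$ points of $\Lambda$. Its first $s$ derivatives are bounded when $q\ge m^{2s-1}$. Thus bounds on finitely many derivatives, in place of (C1), could give only a polynomial range in Theorem 2.

## 5 Concluding remarks

The barrier $q=o(m^3)$ comes from simulating at the maximum likelihood estimates of the nuisance parameters. With matched values, the standard pivots can be bootstrapped for exponentially many strata, with an error bound that does not deteriorate as $q$ grows in that range. For the signed likelihood root and the score statistic, the method stops being efficient only when every test does.

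Some questions remain. For the Wald statistic, the result is limited to the exponential range. The order $m^{-1}$ in (6) is not claimed to be optimal, and the case $q<m$ has not been considered. For a fixed model with $\log q$ a large multiple of $m$, Theorem 3 reduces the existence of an efficient test to the condition $\mathcal R=o(n)$, but we do not know whether that condition always holds.

The results concern exact bootstrap probabilities and exact expectations in (3). The computation of $D$ and $\lambda^\dagger$, and the behaviour of the method for small $m$, have not been studied numerically.

## Appendix

### Local representation of the stratum quantities

Fix a stratum $i$ and a point $\vartheta_0=(\psi,\lambda_0)$ with $\lambda_0\in\Lambda$. Expectations are at $\vartheta_0$ unless otherwise indicated. Put $M_i=\sum_jM_{ij}$.

By Cauchy's inequalities, derivatives of $l_{ij}$ of any fixed order are bounded by $CM_{ij}$ within distance $\rho$ of $\Theta$. Hence, for complex $z$ in a disc of fixed radius about $\lambda_0$, the ratio $L_j(z)=\exp\{l_{ij}(\psi,z)-l_{ij}(\vartheta_0)\}$ satisfies
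$$
EL_j(z)=1,\qquad E|L_j(z)-1|^2\le C|z-\lambda_0|^2.\tag{A1}
$$
The first identity follows by analytic continuation. The same reasoning applies at any point of $\Theta$ and to both coordinates, so the Bartlett identities hold. The stratum information matrix divided by $m$ has bounded derivatives of each fixed order and, by (C2), eigenvalues in $[2\kappa,C]$.

Let $\mathcal H$ be the Hilbert space of square-integrable holomorphic functions on $\Omega$. Its norm controls derivatives of each fixed order, uniformly within distance $\rho$ of $\Theta$. Regard $X=l_i/m$ as a random element of $\mathcal H$, and put $\mu=EX$ and $d=\|X-\mu\|$.

We use the following Bernstein inequality (Pinelis and Sakhanenko, 1986). If independent centred elements $\xi_j$ of a separable Hilbert space satisfy $\sum_jE\|\xi_j\|^k\le k!\,v\,h^{k-2}/2$ for all $k\ge2$, then
$$
\mathrm{pr}\Big(\Big\|\sum_j\xi_j\Big\|\ge x\Big)\le2\exp\{-x^2/(2v+2hx)\}.
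$$
With (C1), this gives
$$
\mathrm{pr}(d\ge x)\le2e^{-cm\min(x,x^2)},\qquad(Ed^p)^{1/p}\le C(p/m)^{1/2}\quad(2\le p\le2m).\tag{A2}
$$

Choose small constants $\delta_1$, $\delta_2$ and $\eta$, in that order, and let $\mathcal B=\{x\in\mathcal H:\|x-\mu\|<\eta\}$. For $x\in\mathcal B$ and complex $t,w$ with $|t|<2\delta_2$ and $|w-\lambda_0|\le\delta_1$, the Hessian of $x$ at $(\psi+t,w)$ is within $C(\delta_1+\eta)$ of the Hessian of $\mu$ at $\vartheta_0$.

Since $\nabla\mu(\vartheta_0)=0$, Rouché's theorem shows that $\partial_\lambda x(\psi+t,\cdot)$ has exactly one zero $\hat w(x,t)$ in the disc $|w-\lambda_0|<\delta_1$. By the implicit function theorem, $\hat w$ is holomorphic in $(x,t)$.

The event $\mathcal E_i=\{d<\eta/2\}$ has probability at least $1-2e^{-cm}$. On it, (C2) gives
$$
X(\psi+t,w)-X(\vartheta_0)\le-\kappa\{t^2+(w-\lambda_0)^2\}+C\eta
$$
throughout $\Theta$, while $X(\psi+t,\lambda_0)-X(\vartheta_0)\ge-C(t^2+\eta)$. So, for real $|t|<2\delta_2$, the maximizer $\hat\lambda_{i,\psi+t}$ lies in the disc and equals $\hat w(X,t)$.

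It follows that, on $\mathcal E_i$, the quantities $\hat\lambda_{i\psi}$, $U_p^i/m$ and $j_p^i(\psi+t)/m$ are values at $X$ of bounded holomorphic functions on $\mathcal B$. The last is jointly holomorphic in $t$, and is at least $\kappa$ for real $t$. Write $h_i(t)=l_p^i(\psi+t)-l_p^i(\psi)$. Taking $\eta$ small relative to $\delta_2^2$, we obtain on $\mathcal E_i$
$$
h_i(t)\le tU_p^i\,1(|t|\le\delta_2)-\kappa mt^2/2\qquad(\psi+t\in\Psi).\tag{A3}
$$
On the whole sample space, $|U_p^i|\le CM_i$ and $|h_i(t)|\le CM_i|t|$.

Finally, let $F$ be holomorphic on $\mathcal B$ with $|F|\le C$, and let $P_{r-1}$ be its Taylor polynomial of degree $r-1$ at $\mu$. Cauchy's inequalities bound the term of degree $k$ at $X$ by $C(d/\eta)^k$. Summing over $k\ge r$ on $\mathcal E_i$, and over $k<r$ off $\mathcal E_i$, gives
$$
|F(X)1_{\mathcal E_i}-P_{r-1}(X)|\le2C(2d/\eta)^r.\tag{A4}
$$

### Proof of Lemma 1

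Take $\lambda_0=\lambda_i$. The function representing $U_p^i/m$ vanishes at $\mu$, and its linear term is $U_{\psi|\lambda_i}/m$. By (A2) and (A4) with $r=2$, $EN_i^4\le C$. With $r=3$,
$$
N_i=m\,\mathcal Q(X-\mu)+N_i',\qquad E(N_i')^2\le C/m,
$$
where $\mathcal Q$ is a bounded quadratic form.

Both $U_{\psi|\lambda_i}$ and $m(X-\mu)$ are sums of $m$ independent centred terms. In $E\{U_{\psi|\lambda_i}\,m\mathcal Q(X-\mu)\}$, only products with three equal indices contribute, so this expectation is $O(1)$. Also $E(U_{\psi|\lambda_i}N_i')=O(1)$ by the Cauchy–Schwarz inequality. Hence $\mathrm{Var}\,U_p^i=i_{\psi\psi|\lambda_i}+O(1)$.

Applying (A4) to $\hat w(\cdot,0)$ shows that $E(\hat\lambda_{i\psi}-\lambda_i)$ and $E(\hat\lambda_{i\psi}-\lambda_i)^2$ are $O(m^{-1})$. Taylor expansion then gives $EI_i=i_{\psi\psi|\lambda_i}+O(1)$ and $\mathrm{Var}\,I_i\le Cm$. This proves (a), and (b) for the component $I$.

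For $J$, use the Hilbert norm $\{f(0)^2+\int(f')^2\}^{1/2}$ on $|t|\le m^{-1/2}$. It dominates the supremum norm up to a constant. In this norm, $J_i1_{\mathcal E_i}$ is within $Cmd$ of a nonrandom function, and $J_i1_{\mathcal E_i^c}$ has norm at most $Cm^21_{\mathcal E_i^c}$. Each therefore has variance at most $Cm$, and variances add over strata. This proves (b) for $J$. It also covers $G_i1_{\mathcal E_i}$, because on $\mathcal E_i$
$$
G_i(t)=-t\int_0^1(1-s)J_i(st)\,ds .
$$

It remains to treat $G_i1_{\mathcal E_i^c}$. The function $h_i(t)+CM_it^2$ is a supremum of convex functions, so $G_i(t)+CM_it$ is nondecreasing. Thus $G_i1_{\mathcal E_i^c}$ is a difference of two nondecreasing functions, each bounded by $e_i=CM_i1_{\mathcal E_i^c}$.

Independent random nondecreasing functions with $|f_i|\le e_i$ satisfy
$$
E\sup_t\Big|\sum_i\{f_i(t)-Ef_i(t)\}\Big|^2\le C\sum_iEe_i^2 .
$$
To see this, symmetrize with random signs and condition on the $(f_i,e_i)$. Each $f_i+e_i$ is $2e_i$ times an average of indicators of upper half-lines. Such half-lines are nested, so Jensen's and Doob's inequalities give the bound.

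The weight in the norm of $G$ is at most $m$. The contribution to (b) is therefore at most $Cqm^4e^{-cm}\le Cn$. ∎

### Proof of Lemma 2

We prove (a) for the standardized sum over any set of at least $q/3$ strata. By Lemma 1(a), the variable $(U_p^i-b_i)/m^{1/2}$ has variance $\sigma_i^2\in[c,C]$, third moment $O(m^{-1/2})$ and fourth moment $O(1)$. For a small constant $s_0$, its characteristic function $\phi_i$ therefore satisfies
$$
|\log\phi_i(s)+\sigma_i^2s^2/2|\le C(|s|^3m^{-1/2}+s^4)\qquad(|s|\le s_0).
$$

The characteristic function of $U_{\psi|\lambda_i}/m^{1/2}$ has modulus at most $e^{-cs^2}$ for $|s|\le cm^{1/2}$, by the usual bound for sums of independent variables with bounded third moments. It follows that, for a small constant $c_1$,
$$
|\phi_i(s)|\le e^{-cs^2}+C|s|m^{-1/2}\le1-c\qquad(s_0\le|s|\le c_1m^{1/2}).
$$

Let $\phi$ be the characteristic function of the standardized sum, and let $\tau^2=\sum_i\sigma_i^2\asymp q$. Since $q\ge m$, the first bound gives
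$$
|\phi(t)-e^{-t^2/2}|\le Cm^{-1}(|t|^3+t^4)e^{-t^2/4}\qquad(|t|\le s_0\tau).
$$
The second gives $|\phi(t)|\le e^{-cq}$ for $s_0\tau\le|t|\le cm$. Esseen's smoothing inequality, with cutoff $cm$, proves (a).

For (b), divide the strata into two halves, with sums $V'$ and $V''$ of the $V_i$. The event in question implies
$$
|U_p-x|\le y+2\|V'\|\qquad\text{or}\qquad|U_p-x|\le y+2\|V''\| .
$$
Conditionally on the first half, the first inequality confines the profile score of the second half to an interval of length $2y+4\|V'\|$. By (a), this has conditional probability at most $C\{m^{-1}+(y+\|V'\|)n^{-1/2}\}$. Take expectations, and treat the second inequality in the same way. ∎

### Proof of Lemma 3

*Score statistic.* Let $\mathcal Y_S$ contain all samples. Write $S=n^{1/2}a\omega$, where $\omega=(I/n)^{-1/2}\in[c,C]$. Then $|\omega^\dagger-\omega|\le C\|A^\dagger-A\|/n$, and the claim follows from
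$$
a^\dagger\omega^\dagger-a\omega=(a^\dagger-a)\omega^\dagger+a(\omega^\dagger-\omega).\tag{A5}
$$

*Signed likelihood root.* Put $\hat t=\hat\psi-\psi$, $h=\sum_ih_i$ and $\zeta=n^{-1}\sum_iM_i1_{\mathcal E_i^c}$. Then $E\zeta\le Ce^{-cm}$, and $\zeta$ bounds the fraction of strata in which $\mathcal E_i$ fails. When $\zeta\le m^{-1}$, (A3) gives
$$
h(t)\le n|t|(|a|+C\zeta)-\kappa nt^2/4 .
$$
Since $h(\hat t)\ge0$, it follows that $|\hat t|\le C(|a|+m^{-1})$.

Let $\mathcal Y_R$ be the set of samples satisfying this last inequality and $|\hat t|\le m^{-1/2}$. As $Ea^2\le Cm^{-2}$, its complement has probability at most $C/m$.

Take two samples in $\mathcal Y_R$ satisfying the inequality of the lemma. By symmetry, assume $U_p^\dagger>U_p$. We have $h(t)=t\{U_p+G(t)\}$. By the definition of the norm, $h^\dagger(t)-h(t)$ has the strict sign of $t$ at any nonzero $t\in\{\hat t,\hat t^\dagger\}$. There are three cases.

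- If $\hat t>0$, then $h^\dagger(\hat t^\dagger)\ge h^\dagger(\hat t)>h(\hat t)\ge h(\hat t^\dagger)$. Hence $\hat t^\dagger>0$ and $R^\dagger>R$.
- If $\hat t^\dagger<0$, then $h(\hat t)\ge h(\hat t^\dagger)>h^\dagger(\hat t^\dagger)\ge h^\dagger(\hat t)$. Hence $\hat t<0$ and $R^\dagger>R$.
- Otherwise $R\le0\le R^\dagger$. Equality would make the interior point $\psi$ a maximizer of both profile likelihoods. This would force $U_p=U_p^\dagger=0$, which is excluded.

*Wald statistic.* Let $\mathcal Y_T$ consist of the samples in $\mathcal Y_R$ for which $l_p'(\psi)=U_p$ and, on $|t|\le m^{-1/2}$, the function $f(t)=j_p(\psi+t)/n$ equals $J(t)/n$ and satisfies $\kappa\le f\le C$ and $|f'|\le C$. This set contains $\mathcal Y_R\cap\bigcap_i\mathcal E_i$, which gives the probability bound.

On $\mathcal Y_T$ we have $a=\int_0^{\hat t}f$, so $|a|\le Cm^{-1/2}$ and
$$
T=n^{1/2}a\omega,\qquad\omega=f(\hat t)^{1/2}\Big/\int_0^1f(s\hat t)\,ds\in[c,C].
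$$
Subtracting the equations for $a$ and $a^\dagger$ gives
$$
|\hat t^\dagger-\hat t|\le C(|a^\dagger-a|+\|A^\dagger-A\|/n).
$$
The same bound then holds for $|\omega^\dagger-\omega|$. In (A5), the term $C|a|\,|a^\dagger-a|$ is at most half of $|a^\dagger-a|\,\omega^\dagger$ for large $m$, and the claim follows. ∎

### Derivation of (5)

In this subsection $\lambda$ denotes the scalar nuisance parameter of stratum $i$. We first show that $b_i$ is exponentially close to an analytic function, and then estimate that function.

*Step 1: analytic approximation.* We claim that there is a constant $\delta_3>0$ with the following property. For each $\lambda_0\in\Lambda$, there is a function $\beta$, holomorphic near the disc $|z-\lambda_0|\le\delta_3$ and real on the real line, such that on this disc
$$
|\beta|\le C,\qquad|b_i(\lambda)-\beta(\lambda)|\le Ce^{-cm}\quad(\lambda\in\Lambda).\tag{A6}
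$$

For $x\in\mathcal B$ and $|w-\lambda_0|<\delta_1$, put $w_s=w+s\{\hat w(x,0)-w\}$ and
$$
H(x,w)=-\int_0^1\partial_\psi\partial_\lambda x(\psi,w_s)\,ds\Big/\int_0^1\partial_\lambda^2x(\psi,w_s)\,ds .
$$
The denominator has modulus at least $\kappa$, so $H$ is bounded and holomorphic. Since $\partial_\lambda x$ vanishes at $(\psi,\hat w(x,0))$, we have on $\mathcal E_i$ the exact identity
$$
U_p^i=U_\psi^i(\psi,w)+H(X,w)\,U_{\lambda_i}(\psi,w).
$$

By (A1), the mean of $X$ under $\lambda$ is within $C|\lambda-\lambda_0|$ of $\mu$. For $\lambda$ near $\lambda_0$, (A2) applied at $\lambda$ therefore gives $\mathrm{pr}_\lambda(\mathcal E_i^c)\le2e^{-cm}$. Set $w=\lambda$ in the identity and use $E_\lambda U_\psi^i(\psi,\lambda)=0$. This gives
$$
b_i(\lambda)=\partial_z\Gamma(z,w)\big|_{z=w=\lambda}+O(e^{-cm}),\qquad\Gamma(z,w)=E\Big\{H(X,w)1_{\mathcal E_i}\prod_jL_j(z)\Big\}.
$$
The function $\Gamma$ is holomorphic. By Cauchy's inequality, (A6) will follow with $\beta(z)=\partial_z\Gamma(z,w)|_{w=z}$ once $\Gamma$ is shown to be bounded for $z$ and $w$ within $2\delta_3$ of $\lambda_0$.

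Expand $\prod_jL_j(z)=\sum_{r=0}^m\Pi_r$, where $\Pi_r$ is the sum of $\prod_{j\in\mathcal J}\{L_j(z)-1\}$ over all sets $\mathcal J$ of size $r$. By (A1) and independence, these products are orthogonal, and for $r\ge1$
$$
E|\Pi_r|^2\le\binom mr(C\delta_3^2)^r\le(Cm\delta_3^2/r)^r .
$$
Moreover, $\Pi_r$ is orthogonal to every square-integrable function of fewer than $r$ observations.

The Taylor polynomial $P_{r-1}(X)$ of $H(\cdot,w)$ is a sum of such functions, so it may be subtracted from $H(X,w)1_{\mathcal E_i}$. By (A4), (A2) and the Cauchy–Schwarz inequality,
$$
|E\{H(X,w)1_{\mathcal E_i}\Pi_r\}|\le C\,(Cr/m)^{r/2}(Cm\delta_3^2/r)^{r/2}=C(C\delta_3)^r .
$$
For small $\delta_3$ these bounds are summable uniformly in $m$. This proves (A6).

*Step 2: the estimator.* Let $\delta_4$ be a small constant and $h$ a large integer, both chosen below. Maximize over $\Lambda$ the likelihood of the first $\lfloor m/2\rfloor$ observations, and round the result to a fixed finite $\delta_4$-net of $\Lambda$. Call the rounded value $\lambda_0$. By the second part of (C2) and the Bernstein inequality,
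$$
\mathrm{pr}_\lambda(|\lambda_0-\lambda|>2\delta_4)\le2e^{-c_2m},\tag{A7}
$$
where $c_2>0$ depends on $\delta_4$ but not on $h$.

Condition on these observations, and take the function $\beta$ associated with $\lambda_0$. From the remaining observations form $k=\lfloor m/(2h)\rfloor$ blocks of size $h$, indexed modulo $k$. For block $s$, define
$$
t_s=\frac{\sum_j\partial_\lambda l_{ij}(\vartheta_0)}{\sum_jE\{\partial_\lambda l_{ij}(\vartheta_0)\}^2},\qquad\tau_s(z)=\frac{\sum_jE\{\partial_\lambda l_{ij}(\vartheta_0)L_j(z)\}}{\sum_jE\{\partial_\lambda l_{ij}(\vartheta_0)\}^2},
$$
with sums over the block. The denominator is at least $2\kappa h$. Hence $\mathrm{Var}_\lambda t_s\le C/h$ and $E_\lambda t_s^2\le C$ for all $\lambda\in\Lambda$. For $\lambda$ near $\lambda_0$, $E_\lambda t_s=\tau_s(\lambda)$.

The function $\tau_s$ is bounded and holomorphic, with $\tau_s(\lambda_0)=0$ and $\tau_s'(\lambda_0)=1$. After reducing $\delta_3$, independently of $h$, we have
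$$
|\tau_s(z)-(z-\lambda_0)|\le|z-\lambda_0|/2\qquad(|z-\lambda_0|\le\delta_3).
$$

Define recursively
$$
\beta_{s,0}=\beta,\qquad\gamma_{s,r}=\beta_{s,r}(\lambda_0),\qquad\beta_{s,r+1}=(\beta_{s,r}-\gamma_{s,r})/\tau_{s+r+1}.
$$
These functions are holomorphic on the disc. By the maximum principle, $|\beta_{s,r}|\le CC_0^r$ with $C_0=4/\delta_3$. For every $s$,
$$
\beta=\sum_{r=0}^{k-1}\gamma_{s,r}\,\tau_{s+1}\cdots\tau_{s+r}+\beta_{s,k}\,\tau_{s+1}\cdots\tau_{s+k}.\tag{A8}
$$
The estimator is
$$
D_i=\sum_{r=0}^{k-1}\frac1k\sum_{s=1}^k\gamma_{s,r}\,t_{s+1}\cdots t_{s+r}.
$$

Take $\delta_4=1/(12C_0)$. When $|\lambda_0-\lambda|\le2\delta_4$ and $h$ is large enough,
$$
E_\lambda t_s^2\le9\delta_4^2+C/h\le(2C_0)^{-2}.
$$
The blocks are independent. By (A8) and (A6), the conditional bias of $D_i$ is therefore at most $C(2^{-k}+e^{-cm})$.

Each term in the $r$th inner average has second moment at most $C4^{-r}$, and is independent of all but at most $2r$ terms of that average. The conditional standard deviation of $D_i$ is thus at most
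$$
C\sum_{r\ge1}(r/k)^{1/2}2^{-r}\le Ck^{-1/2}.
$$

When $|\lambda_0-\lambda|>2\delta_4$, the conditional second moment of $D_i$ is at most $C_1^k$, where $C_1\ge1$ does not depend on $h$. Increase $h$ until $C_1^k\le e^{c_2m/2}$. By (A7), this event then contributes $O(e^{-cm})$ to both the bias and the mean squared error. Since $h$ is now a constant, $k\ge cm$, and (5) follows. ∎
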